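# A short proof of exponential convergence for one-facilitated kinetically constrained models on ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martinelli, Shapira and Toninelli proved that the δ-West process converges exponentially fast to equilibrium when δ is small. We give a short, self-contained proof consisting of one differential inequality and a restart argument. It works for every δ > 0. It also applies to the FA-1f model at every density, which proves their Conjectures 1 and 2. We add a short proof, with an explicit rate, of their theorem on the double flip process.

## 1. Results

Fix $q\in(0,1)$ and let $p=1-q$. In a configuration $\eta\in\{0,1\}^{\mathbb Z}$, site $x$ is *infected* if $\eta_x=0$ and *healthy* otherwise. A set is healthy if all its sites are, and $\mathbf 1$ is the all-healthy configuration. Let $\pi$ be the product measure with $\pi(\eta_x=1)=p$, and let $\pi_x$ be the average over $\eta_x$. We study the process with generator
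$$
Lf=\sum_{x\in\mathbb Z}c_x\,(\pi_xf-f),\qquad c_x(\eta)=c(\eta_{x-1},\eta_{x+1}),
$$
where $c(1,1)=0$ and the other three values of $c$ are positive. This includes:

- the δ-West process, $c_x=(1-\eta_{x-1})+\delta(1-\eta_{x+1})$ with $\delta>0$;
- the biased annihilating branching process (BABP), which is the case $\delta=1$;
- the Fredrickson–Andersen model FA-1f, $c_x=1-\eta_{x-1}\eta_{x+1}$.

### What was known

The main theorem of Martinelli, Shapira and Toninelli [MST, Theorem 4.1] concerns the δ-West process with $0<\delta\le\delta_0(q)$. It states that expectations of local functions converge exponentially fast to their $\pi$-averages. The initial law is either a nontrivial Bernoulli product measure, or has an infection in every $M$ consecutive sites.

Their proof, the only one I know, constructs space-time barriers and gates and counts them using supercritical oriented percolation. It then derives a logarithmic Sobolev inequality for a restricted chain from the spectral gap of the East model. Finally it applies the hypercontractivity scheme of [BCMRT].

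For FA-1f, exponential convergence from such initial laws was proved for $q>1/2$ in [BCMRT]. Convergence for all $q$ is Conjecture 1 of [MST], still listed as open in [GM], and its exponential form is their Conjecture 2. For BABP, exponential convergence from Bernoulli laws is proved in [MST]. Convergence from finitely many infections was known for $q/p>1/3$ [M], later improved to $q/p>0.0347$ [S].

### What is new

Let $\Lambda_k=\{-k,\dots,k\}$ and $X(\eta)=\min\{|x|:\eta_x=0\}$.

**Theorem A.** *There are $C,\kappa,v>0$, depending only on $q$ and $c$, such that for all $\eta\ne\mathbf 1$, all $t,\ell\ge0$ and all $f$ depending only on $\Lambda_\ell$,*
$$
|\mathbb E_\eta f(\eta(t))-\pi(f)|\le C\|f\|_\infty\,e^{\kappa(\ell+X(\eta)-vt)}.
$$

For any initial law $\nu$ it follows that
$$
|\mathbb E_\nu f(\eta(t))-\pi(f)|\le\|f\|_\infty\Big(2\,\nu(X>vt/2)+Ce^{\kappa(\ell-vt/2)}\Big).
$$
The right side tends to zero if $\nu(\{\mathbf 1\})=0$. It does so exponentially fast if $X$ has an exponential tail, as it has under both kinds of initial law above. **This proves [MST, Theorem 4.1], for every $\delta>0$, as well as Conjectures 1 and 2 of [MST].**

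The proof (Sections 2 and 3) needs no percolation, restricted chain, logarithmic Sobolev inequality or hypercontractivity. Its one input is a classical Poincaré inequality, which we also reprove.

Two other theorems are called main results in their sections of [MST]. These are the exponential ergodicity of the double flip process (Theorem 5.2) and the linear growth of FA-1f (Theorem 6.2). We prove them in Sections 4 and 5. We do not treat the general results on stationary measures or the East-polluted model.

**Borrowed ideas.** Bounding the entropy flux into a box by the dissipation at its boundary goes back to Holley and Stroock [HS], and weighted sums of local entropies to Fritz [F]. Restart arguments are standard; see [BDT] for one in FA-1f. The new step is to run the entropy argument with $g^{1+s}$ in place of $g\log g$, uniformly in small $s$, for a process with one extra move.

### Construction

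Let $R=1+\max c$. Each site has a Poisson clock of rate $R$. Each ring carries an independent uniform mark in $[0,R]$ and a Bernoulli($p$) coin. The site is reset to the coin if the mark is below its current rate. Almost surely, the trajectory in a bounded space-time region depends on only finitely many initial spins.

We write $\nabla_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$ and $\rho=\min(p,q)$.

## 2. With one extra move, the initial state is forgotten

Let $j(t)\ge0$ be an integer-valued step function. The *modified process* $\tilde\eta(t)$ has rates
$$
\tilde c_x=c_x+\mathbb 1\{x=j(t)+1\text{ and }\Lambda_{j(t)}\text{ is healthy}\}.
$$
Since $\tilde c_x$ does not depend on $\eta_x$, the measure $\pi$ is stationary, and the generator satisfies
$$
\pi(G\,\tilde L_tF)=-pq\sum_x\pi(\tilde c_x\,\nabla_xF\,\nabla_xG)\tag{1}
$$
for local $F,G$.

**Proposition 1.** *There are $C_1,\alpha>0$, depending only on $q$ and $c$, with the following property. If $j<K$ on $[0,t]$ and $f$ depends only on $\Lambda_K$, then for every $\eta$,*
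$$
|\mathbb E_\eta f(\tilde\eta(t))-\pi(f)|\le C_1\|f\|_\infty\, e^{K-\alpha t}.
$$

We need two lemmas. The first is the known spectral gap of FA-1f on an interval [CMRT, Theorem 6.4]. A short proof is given in Section 4.

**Lemma 2.** *For every finite interval $I$ and every function $h$ on $\{0,1\}^I$,*
$$
\min_{z\in\mathbb R}\pi\big((h-z)^2;\ \eta_I\neq\mathbf 1\big)\le C(q)\sum_{\substack{x,x'\in I\\|x-x'|=1}}\pi\big((1-\eta_{x'})(\nabla_xh)^2\big).
$$

The second is calculus. For $0<s\le1$ and $a,b\ge0$, put
$$
r=\frac{1+s}2,\qquad \Theta(a,b)=\frac{(a-b)(a^s-b^s)}{s}=(b-a)\int_a^bu^{s-1}\,du .
$$

**Lemma 3.**

1. *$\Theta$ is jointly convex.*
2. *$(a^r-b^r)^2\le\Theta(a,b)$.*
3. *If $0\le a'\le a/\rho^2$ and $0\le b'\le b/\rho^2$, then*
$$
-\frac{(a^s-b^s)(a'-b')}{s}\le\frac2\rho\,|a^r-b^r|\,\sqrt{\Theta(a',b')}.
$$

*Proof.* For part 1, write $\Theta(a,b)=\int_0^1(a-b)^2/(ua+(1-u)b)^{1-s}\,du$. The integrand is convex because its denominator is concave, while $x^2/w$ is jointly convex and decreasing in $w>0$.

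Part 2 is Cauchy–Schwarz applied to $b^r-a^r=r\int_a^bu^{(s-1)/2}du$.

In part 3, the left side is positive only if, up to symmetry, $a<b$ and $a'>b'$. Then $a>0$, and we multiply the two bounds
$$
\frac{b^s-a^s}s\le a^{r-1}\int_a^bu^{r-1}du\le2a^{r-1}(b^r-a^r),
$$
$$
a'-b'\le (a')^{1-r}\sqrt{\Theta(a',b')}\le\frac{a^{1-r}}\rho\sqrt{\Theta(a',b')}.\qquad\square
$$

*Proof of Proposition 1.* Throughout, $k\ge K$. Let $g_k$ be the density, with respect to $\pi$, of the law of the modified process in $\Lambda_k$ at the current time. It is the average of $g_{k+1}$ over the two outer spins. Hence
$$
g_{k+1}\le g_k/\rho^2,\qquad g_k\le\rho^{-(2k+1)}.\tag{2}
$$
For $x\in\Lambda_k$, split $\tilde c_x=c_x^k+b_x^k$, where $c_x^k$ is the minimum of $\tilde c_x$ over the spins outside $\Lambda_k$. Then $0\le b_x^k\le R$, and $b_x^k=0$ unless $x=\pm k$. Write $\Theta_x(g)=\Theta(g|_{\eta_x=1},g|_{\eta_x=0})$ and set
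$$
V_k=\pi(g_k^{1+s})-1,\qquad D_k=\sum_{x\in\Lambda_k}\pi\big(c_x^k\,\Theta_x(g_k)\big).
$$
The exponent $s$ will be chosen in Step 3.

**Step 1: the Poincaré inequality.** There is $C_0=C_0(q,c)\ge1$ such that, for all $h$ on $\{0,1\}^{\Lambda_k}$,
$$
\operatorname{Var}_\pi(h)\le C_0\sum_{x\in\Lambda_k}\pi\big(c_x^k(\nabla_xh)^2\big).
$$
Indeed, let $z$ be the minimiser in Lemma 2. That lemma bounds the contribution to $\pi((h-z)^2)$ of all configurations except $\mathbf 1$. If $\xi$ has its only infection at $j+1$, the remaining contribution is
$$
\pi(\mathbf 1)(h(\mathbf 1)-z)^2\le2\pi(\mathbf 1)(h(\mathbf 1)-h(\xi))^2+\frac{2p}q\,\pi(\xi)(h(\xi)-z)^2.
$$
The extra move controls the first term, and Lemma 2 controls the second.

Take $h=g_k^r$. Jensen's inequality gives $V_k\ge0$ and $\pi(g_k^r)\le1$. By Lemma 3(2),
$$
0\le V_k\le\operatorname{Var}_\pi(g_k^r)\le C_0D_k.\tag{3}
$$

**Step 2: the flux through the boundary.** Let $\omega=s(1+s)pq$. The forward equation gives $V_k'=(1+s)\,\pi(g_{k+1}\tilde L_t(g_k^s))$, away from the jumps of $j$. Apply (1) and split the rates. In the terms containing $c_x^k$ we may average out the two outer spins, which turns $g_{k+1}$ into $g_k$. Thus
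$$
\frac{V_k'}\omega=-D_k+J_k,\qquad J_k=-\frac1s\sum_{x=\pm k}\pi\big(b_x^k\,\nabla_x(g_k^s)\,\nabla_xg_{k+1}\big).
$$
For $x\in\Lambda_k$ we have $c_x^{k+1}=c_x^k+b_x^k$. Also $\pi(c_x^k\Theta_x(g_{k+1}))\ge\pi(c_x^k\Theta_x(g_k))$, by convexity of $\Theta$. Therefore
$$
\sum_{x=\pm k}\pi\big(b_x^k\,\Theta_x(g_{k+1})\big)\le D_{k+1}-D_k.
$$
Moreover $pq\,\pi((\nabla_xh)^2)\le\operatorname{Var}_\pi(h)$ for every $h$. So Lemma 3(3), Cauchy–Schwarz and (3) give
$$
J_k\le\frac2\rho\Big(\frac{2RC_0}{pq}D_k\Big)^{1/2}(D_{k+1}-D_k)^{1/2}\le\frac{D_k}2+A(D_{k+1}-D_k),
$$
where $A=4RC_0/(\rho^2pq)\ge 1$. We have proved
$$
\frac{V_k'}\omega\le-\frac{D_k}2+A\,(D_{k+1}-D_k),\qquad\text{with $A$ independent of $s$.}\tag{4}
$$

**Step 3: summation.** Define $\theta$ by $\theta^{-1}=1+1/(4A)$. Then fix $s$ so small that $\theta\rho^{-2s}<1$, and let
$$
\Phi=\sum_{k\ge K}\theta^kV_k.
$$
By (2), the quantities $V_k$, $|V_k'|$ and $D_k$ are $O(k\rho^{-2sk})$, uniformly in time. So we may differentiate term by term, and $\Phi(0)$ is bounded by a constant depending only on $q$ and $c$. Shifting the index gives
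$$
A\sum_{k\ge K}\theta^k(D_{k+1}-D_k)\le\frac14\sum_{k\ge K}\theta^kD_k.
$$
Hence, by (4) and (3),
$$
\Phi'\le-\frac\omega4\sum_{k\ge K}\theta^kD_k\le-\frac{\omega}{4C_0}\,\Phi.
$$
Finally, Pinsker's inequality and $\log g\le(g^s-1)/s$ give, at time $t$,
$$
\big(\pi|g_K-1|\big)^2\le2\pi(g_K\log g_K)\le\frac2sV_K\le\frac2s\,\theta^{-K}\Phi(0)\,e^{-\omega t/(4C_0)}.
$$
Since $\theta^{-1}\le5/4$, the proposition follows with $\alpha=\omega/(8C_0)$. $\square$

A small positive $s$ avoids two obstacles. For $s=1$ the series $\Phi(0)$ would diverge. For relative entropy, the analogue of (3) would be a uniform inequality of logarithmic Sobolev type, which is unavailable for these models.

## 3. Removing the extra move: proof of Theorem A

Take $v=\alpha/4$ and $j(t)=n+\lfloor vt\rfloor$, where $n\ge1$ will be fixed in Step 2. Apply Proposition 1 on $[t/2,t]$ with $K=j(t)+1$. For $|f|\le1$ depending only on $\Lambda_{j(t)}$, it gives
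$$
\big|\mathbb E_\eta[f(\tilde\eta(t))\mid\mathcal F_{t/2}]-\pi(f)\big|\le C_1e^{n+1-vt},\tag{5}
$$
where $\mathcal F_{t/2}$ is the history up to time $t/2$.

Run the original and modified processes from the same configuration, with the same clocks, marks and coins. They agree up to and including the time
$$
\tau=\inf\{t\ge0:\ \Lambda_{j(t)}\text{ is healthy in }\eta(t)\}.
$$

**Step 1: $\tau$ is unlikely to be large and finite.** A site can heal only next to an infection, so a flip increases $X$ by at most one. Also $j$ is nondecreasing. Hence, if $0<\tau<\infty$, then $\tau$ is a ring at one of the sites $\pm j(\tau)$, and
$$
X(\eta(\tau-))=j(\tau),\qquad X(\eta(\tau))=j(\tau)+1.\tag{6}
$$
Taking the expected number of such rings in the modified process gives
$$
\mathbb P_\eta(t<\tau<\infty)\le2R\int_t^\infty\mathbb P_\eta\big(X(\tilde\eta(u))\ge j(u)\big)\,du.\tag{7}
$$
By (5), the integrand is at most $p^{2j(u)-1}+C_1e^{n+1-vu}$. So there are $\beta\in(0,v]$ and $C_2=C_2(n)$ such that
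$$
\mathbb P_\eta(t<\tau<\infty)\le C_2e^{-\beta t}\qquad\text{for all }\eta\text{ and }t\ge0.\tag{8}
$$

**Step 2: $\tau=\infty$ with uniformly positive probability.** Let $\varphi(\eta)=\mathbb P_\eta(\tau=\infty)$. By (8), $\varphi$ is a uniform limit of the continuous functions $\eta\mapsto\mathbb P_\eta(\tau>t)$, so it is continuous. Since $\pi$ is stationary for the modified process, (7) gives
$$
1-\pi(\varphi)\le p^{2n+1}+2R\int_0^\infty p^{2j(u)-1}du.
$$
Fix $n$ so large that this is less than $1$. Then $\varphi(\zeta)>0$ for some $\zeta$, which must have an infection at some $x_0\in\Lambda_n$. By continuity there is $N\ge n$ such that $\varphi\ge\varphi(\zeta)/2$ on all configurations agreeing with $\zeta$ in $\Lambda_N$.

Any $\eta$ with $\eta_0=0$ can reach this set of configurations. First infect all of $\Lambda_N$, moving outwards from $0$. Then heal the sites that are healthy in $\zeta$, moving inwards from both ends towards $x_0$. This takes at most $2|\Lambda_N|$ flips, each next to an infection in $\Lambda_N$, and $\Lambda_n$ is never healthy.

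With probability bounded below uniformly in $\eta$, exactly these flips occur in $\Lambda_N$ during $[0,1]$. Since $j(1+t)\ge j(t)$, the Markov property gives $\varepsilon>0$ such that $\varphi(\eta)\ge2\varepsilon$ whenever $\eta_0=0$.

Together with the uniform tail bound (8), this lets us fix $\kappa\in(0,\beta/v]$ so small that
$$
\mathbb E_\eta\big[e^{\kappa(n+1+2v\tau)};\ \tau<\infty\big]\le1-\varepsilon\qquad\text{whenever }\eta_0=0.\tag{9}
$$

**Step 3: restart at $\tau$.** It suffices to treat $f$ depending only on $\Lambda_\ell$ with $|f|\le1$ and $\pi(f)=0$. Fix $T$ and put
$$
W(\eta,t)=e^{\kappa(\ell+X(\eta)-vt)},\qquad M=\sup_{\eta\ne\mathbf 1,\ 0\le t\le T}\frac{|\mathbb E_\eta f(\eta(t))|}{W(\eta,t)}<\infty.
$$
If $W(\eta,t)\ge1$, the ratio is at most $1$. Otherwise $\ell+X(\eta)<vt$. In that case, translate the construction above so that it is centred at an infected site $z$ with $|z|=X(\eta)$. Then $\Lambda_\ell\subset z+\Lambda_{j(t)}$, so (5) and (8) give
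$$
\begin{aligned}
\big|\mathbb E_\eta[f(\eta(t));\tau>t]\big|&\le\big|\mathbb E_\eta[f(\tilde\eta(t));\tau>t/2]\big|+\mathbb P_\eta(t/2<\tau\le t)\\
&\le C_3e^{-\beta t/2},
\end{aligned}
$$
with $C_3=C_3(q,c)\ge1$. Decreasing $\kappa$ preserves (9), so we may assume $\kappa v\le\beta/2$. The last bound is then at most $C_3W(\eta,t)$.

On $\{\tau\le t\}$, (6) provides an infection at time $\tau$ within distance $n+1+v\tau$ of $z$. Hence
$$
W(\eta(\tau),t-\tau)\le W(\eta,t)\,e^{\kappa(n+1+2v\tau)}.
$$
By the strong Markov property and (9),
$$
\big|\mathbb E_\eta[f(\eta(t));\tau\le t]\big|\le(1-\varepsilon)\,M\,W(\eta,t).
$$
Thus $M\le C_3+(1-\varepsilon)M$. So $M\le C_3/\varepsilon$, independently of $T$, $\ell$ and $f$. $\square$

## 4. The double flip process and Lemma 2

This section is independent of Sections 2 and 3. Let $\lambda>0$ and $y=\sqrt{1+\lambda}$. The double flip process (DFP) flips both ends of an edge at rate
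$$
\frac{(y-1)^2}2,\qquad\frac\lambda2,\qquad\frac{(y+1)^2}2\tag{10}
$$
when the edge has respectively zero, one or two infected ends. It is reversible for the product measure $\hat\pi$ with $\hat\pi(\eta_x=1)=(y+1)/(2y)$.

The following is [MST, Theorem 5.2] with explicit constants. The proof there uses a multiscale logarithmic Sobolev estimate and hypercontractivity.

**Theorem B.** *Let $m=\lambda(y-1)^2/(\lambda+2)$. If $f$ depends only on a finite set $S$, then*
$$
\sup_\eta|\hat{\mathbb E}_\eta f(\eta(t))-\hat\pi(f)|\le4|S|\,\|f\|_\infty\,e^{-mt}.
$$

The key observation is that the DFP describes the domain walls of an attractive stochastic Ising model. One could then invoke Holley's theorem [H]. Instead we compare directly with Glauber's solvable dynamics [G], in the manner of Fill and Kahn [FK].

*Proof.* First consider the DFP on $\{1,\dots,N\}$. Define spins $\sigma_0,\dots,\sigma_N\in\{\pm1\}$ by $\sigma_0=1$ and $\sigma_{x-1}\sigma_x=2\eta_x-1$. The spin $\sigma_N$ records the parity of the number of infections. This is conserved, and we fix it.

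A double flip at $\{x,x+1\}$ flips the single spin $\sigma_x$, where $0<x<N$. Its rate $w_x$ is given by (10) when zero, one or two neighbours disagree with $\sigma_x$. Let $Q_t$ be the semigroup of this chain and $\mu$ its reversible law.

Multiply $w_x$ by $\lambda/(\lambda+2)$ whenever $\sigma_{x-1}=\sigma_{x+1}$. This gives the rates
$$
\bar w_x=\frac\lambda2\Big(1-\frac\gamma2\sigma_x(\sigma_{x-1}+\sigma_{x+1})\Big)\le w_x,\qquad\gamma=\frac{2y}{y^2+1}.
$$
The factor does not depend on $\sigma_x$, so the new semigroup $\bar Q_t$ is also reversible for $\mu$. Both rates increase with the number of disagreeing neighbours. So both chains have order-preserving couplings, and both semigroups preserve increasing functions.

Let $\Delta_x$ denote the change of a function when $\sigma_x$ is flipped. For increasing $F$ and $G$,
$$
\frac d{du}\,\mu\big(Q_uF\cdot\bar Q_{t-u}G\big)=-\frac12\sum_x\mu\big((w_x-\bar w_x)\,\Delta_xQ_uF\,\Delta_x\bar Q_{t-u}G\big)\le0.
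$$
Hence $\mu(G\,Q_tF)\le\mu(G\,\bar Q_tF)$. Let $+$ and $-$ be the top and bottom configurations. Taking $F=\sigma_x$ and $G=\mathbb 1_{\{+\}}/\mu(+)-\mathbb 1_{\{-\}}/\mu(-)$ gives
$$
Q_t\sigma_x(+)-Q_t\sigma_x(-)\le\bar Q_t\sigma_x(+)-\bar Q_t\sigma_x(-)=:d_x(t).
$$
The formula for $\bar w_x$ yields the linear system
$$
d_x'=-\lambda d_x+\frac{\lambda\gamma}2(d_{x-1}+d_{x+1}),\qquad d_0=d_N=0.
$$
By the maximum principle, $d_x(t)\le2e^{-\lambda(1-\gamma)t}=2e^{-mt}$.

Under the order-preserving coupling, all copies of the chain lie between those started from $-$ and $+$. So any two copies differ at a given spin with probability at most $e^{-mt}$. As $f$ involves at most $2|S|$ spins, we get, for $\eta,\eta'$ of equal parity,
$$
|\hat{\mathbb E}_\eta f(\eta(t))-\hat{\mathbb E}_{\eta'}f(\eta(t))|\le4|S|\,\|f\|_\infty\,e^{-mt}.\tag{11}
$$
This holds on every finite interval containing $S$.

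Given arbitrary $\eta,\eta'$ on $\mathbb Z$, restrict them to $\Lambda_N$, flip $\eta'_N$ if necessary to match the parities, and let $N\to\infty$. By the graphical construction, (11) then holds on $\mathbb Z$ for all $\eta,\eta'$. Integrating $\eta'$ against $\hat\pi$ completes the proof. $\square$

*Proof of Lemma 2.* We use a Hilbert space form of the quasi-duality of Sudbury and Lloyd [SL]. Take $\lambda=q/p$, so that $1/y=\sqrt p$, and write $\chi_x=2\eta_x-1$.

By (11), an eigenfunction of the DFP on $I$ that decays at a rate less than $m$ is constant on each parity class. Hence the DFP Dirichlet form is at least $m$ times the squared $L^2(\hat\pi)$ distance to $\operatorname{span}\{1,\prod_{x\in I}\chi_x\}$. The left side of Lemma 2 is the squared $L^2(\pi)$ distance to $\operatorname{span}\{1,\prod_{x\in I}\eta_x\}$.

On one site, the linear map $1\mapsto1$, $\eta_x/\sqrt p\mapsto\chi_x$ is an isometry from $L^2(\pi)$ onto $L^2(\hat\pi)$. Indeed, both pairs consist of unit vectors with inner product $\sqrt p$. Its tensor power identifies the two distances.

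It remains to compare the quadratic forms. On two sites, the right side of Lemma 2 has null space $\operatorname{span}\{1,\eta_1\eta_2\}$, and the DFP form has null space $\operatorname{span}\{1,\chi_1\chi_2\}$. After the identification, these are nonnegative forms on a four-dimensional space with the same null space. So they are comparable, with a constant depending only on $q$. Tensor this comparison with the identity on the other sites and sum over the edges of $I$. $\square$

## 5. Linear growth

**Corollary C.** *Start the process of Theorem A with finitely many infections, at least one. Let $X^+(t)$ and $X^-(t)$ be the rightmost and leftmost infections. Almost surely, $X^+(t)/t$ and $-X^-(t)/t$ eventually lie in $[v/5,\,3R]$.*

*Proof.* The position $X^+$ moves by $\pm1$, and only at rings of the clocks at $X^+$ and $X^++1$. These rings form a Poisson process of rate $2R$. This gives the upper bound, and shows that $X^+$ varies by $o(k)$ during $[k,k+1]$.

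By Theorem A, the probability that $[vk/4,vk/2]$ is healthy at integer time $k$ is summable in $k$. The Borel–Cantelli lemma gives the lower bound. The same argument applies to $-X^-$. $\square$

Thus $\max(|X^+|,|X^-|)$ and $X^+-X^-$ both grow linearly, which for FA-1f is [MST, Theorem 6.2]. That theorem also allows $q=1$, where $X^+$ and $-X^-$ simply advance as Poisson processes.
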